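# Counting Tri-Colored Triangulations of High Genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $1+o(1)$, the number of vertex tri-colored triangulations with prescribed numbers of vertices of each color, when these three numbers and the genus all grow in proportion to the area. The answer is expressed through one elementary function of three variables. The proof combines (i) the reduction of a quadratic recursion relation to a linear one at large $N$, (ii) a character expansion, which fixes the overall constant, and (iii) a local limit theorem.

## 1. Introduction

Triangulations with one vertex of each of three colors on every triangle occur in several guises: as hypermaps, as dessins d'enfants, and as completely foldable random surfaces. Di Francesco, Eynard and Guitter [1] generated them by a two-matrix model with one weight per color. They obtained the planar free energy, its critical point $t_*$ and the resulting entropy, and found Painlevé I in the double scaling limit. The planar series also has combinatorial derivations [2,3]. Each fixed genus is now well understood [4,5], and Kazarian and Zograf [6] gave a quadratic recursion for all genera, analogous to that of Goulden and Jackson [7] for uncolored triangulations.

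Much less is known when the genus is proportional to the area, a regime which the double scaling limit does not reach. Budzinski and Louf counted uncolored triangulations of size $n$ there up to a factor $e^{o(n)}$ [8], and obtained limits of ratios for bipartite maps with given face degrees [9]. True equivalents are known for one-face maps [10,11] and one-part monotone Hurwitz numbers [12]. For cubic maps, an asymptotic form was announced in the extended abstract [13], and [14] treats the case of $O(\log n)$ faces. The recent account [15] still lists triangulations among the models with only partial asymptotics. We know of no equivalent for the tri-colored problem in this regime, even with equal weights. In this paper we prove one, keeping track of all three colors.

Let $T_n(V)$ be the number of connected oriented tri-colored triangulations with $2n$ triangles, $V_i$ vertices of color $i$, and a marked edge of type 12. Equivalently, $(n-1)!\,T_n(V)$ counts the transitive triples of permutations of $n$ letters with product $1$ and with $V_1,V_2,V_3$ cycles. The genus is given by $|V|=V_1+V_2+V_3=n+2-2g$. We set
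$$H_n(a)=\sum_V T_n(V)\,a_1^{V_1}a_2^{V_2}a_3^{V_3}.\tag{1.1}$$
The free energy of [1] is $\sum_n H_n(Np)(t/N)^n/n$, where our $p=(p_1,p_2,p_3)$ stands for their $(p,q,z)$.

For $\ell\in(0,\infty)^3$ and $L=\ell_1+\ell_2+\ell_3$, define
$$\sigma=1+\sum_{i=1}^3\frac1{e^{\ell_i}-1}-\frac1{e^L-1},\qquad \Phi=\log\sigma,\qquad W=\prod_{i<j}2\sinh\frac{\ell_i+\ell_j}2,\tag{1.2}$$
and let $M$ be the Hessian matrix of $\Phi$ in the variables $\log\ell_i$. Let $\Delta$ be the open simplex $\{\xi_i>0,\ \xi_1+\xi_2+\xi_3<1\}$. Our main result is the following.

*For every $\xi\in\Delta$, the equations*
$$-\ell_i\,\partial_i\Phi(\ell)=\xi_i,\qquad i=1,2,3,\tag{1.3}$$
*have a unique positive solution, at which $\det M>0$. If $n\to\infty$ with $|V|\equiv n \pmod 2$, then, uniformly for $\xi=V/n$ in compact subsets of $\Delta$,*
$$\boxed{\;T_n(V)\sim\frac1\pi\Big(\frac ne\Big)^n\frac{\sigma^n}{W\sqrt{\det M}}\;\prod_{i=1}^3\frac{\ell_i^{\,V_i+1}}{V_i!}\;}\tag{1.4}$$

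This covers every limit of $g/n$ in $(0,1/2)$ and all positive proportions of the colors.

Two ideas are borrowed. That a subcritical planar coupling governs the growth in high genus comes from [8]. Testing an approximate solution of a linear recursion by a random walk comes from [11]. Here the recursion is not linear, and the constant must be transported from $n=\infty$.

In Sect. 2 we put the recursion of [6] in a form with positive coefficients and study its planar limit. In Sect. 3 we solve it for $n$ of order $N$ or larger, up to a factor independent of $n$. This factor is computed in Sect. 4. In Sect. 5 we extract the coefficients, prove (1.4), and deduce the counts at given genus. Sect. 6 contains a few remarks, and two appendices collect the algebra.

## 2. The Recursion Relation

### 2.1. Preliminaries

Let $e_1,e_2,e_3$ be the elementary symmetric polynomials. Summed over the genus, the recursion of [6, Sect. 2.1] states that $H_0=0$, $H_1=e_3(a)$ and, for $n\ge2$,
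$$\begin{aligned}(n+1)H_n={}&(2n-1)e_1(a)H_{n-1}+(n-2)\big[(n-1)^2+4e_2(a)-e_1(a)^2\big]H_{n-2}\\&+\sum_{j+l=n-2}(6j+4)\,l\,H_jH_l .\end{aligned}\tag{2.1}$$
For real $N\ge1$ we put
$$v_n=nN^{-n-2}H_n(Np),\qquad x=n/N,\qquad e_k=e_k(p).$$
Each $v_n$ is a polynomial in $p$ and $N^{-2}$ with nonnegative coefficients. Its planar part, the value at $N=\infty$, is denoted by $v_n^0$.

The negative term of (2.1) can be removed. In terms of $G_n=(1+\frac1n)v_n-e_1v_{n-1}$, the relation reads
$$G_n-e_1G_{n-1}=\Big(\frac{(n-1)^2}{N^2}+4e_2\Big)v_{n-2}+\sum_{j+l=n-2}\Big(6+\frac2j+\frac2l\Big)v_jv_l ,$$
with $G_1=2v_1$. Solving for $G_n$ gives, for $n\ge2$,
$$\boxed{\begin{aligned}\Big(1+\frac1n\Big)v_n={}&e_1v_{n-1}+2e_1^{n-1}v_1+\sum_{m+l=n-2}e_1^m\Big(\frac{(l+1)^2}{N^2}+4e_2\Big)v_l\\&+\sum_{m+j+l=n-2}e_1^m\Big(6+\frac2j+\frac2l\Big)v_jv_l\end{aligned}}\tag{2.2}$$
where $m\ge0$ and $j,l\ge1$. We say that a term on the right has *length* $d$ if the largest index of $v$ in it is $n-d$.

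From now on $p$ ranges over a compact set $K\subset(0,\infty)^3$, and all estimates are uniform on $K$. The letters $C,c,\kappa$ denote positive constants independent of $n$ and $N$, whose values may change from line to line.

### 2.2. The planar solution

Write $\theta=t\partial_t$. Let $U_i(t)$ be the power series without constant term solving
$$U_i(1-U_j-U_k)=p_it,\qquad \{i,j,k\}=\{1,2,3\}.\tag{2.3}$$
Their coefficients are nonnegative. We use the abbreviations
$$\begin{gathered}b=1-\sum U_i,\qquad s_2=\sum_{i<j}U_iU_j,\qquad P=U_1U_2U_3,\\ \Pi=\prod(1-U_i),\qquad D=b^2-4P,\qquad \gamma=1-e_1t=b+2s_2.\end{gathered}$$
The planar series $h=\sum v_n^0t^n/n$ satisfies [1,2]
$$h=Pb/t^2,\qquad \theta h=P/t^2.\tag{2.4}$$
Appendix A checks this against (2.1), and shows that
$$Q(t):=D/t^2=(1/t-e_1)^2-4e_2-12\,\theta h-4h.\tag{2.5}$$

Let $t_*$ be the smallest radius of convergence of the $U_i$. It is continuous in $p$, because the coefficient of $t^n$ in $U_i$ is a homogeneous polynomial of degree $n$ with nonnegative coefficients. For $t<t_*$, (2.3) gives $U_i<1$ and $p_it<1$. Hence $t_*$ is finite and all our series converge at $t_*$. In particular $v_n^0\le Ct_*^{-n}$.

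The Jacobian of (2.3) is $D$, so Pringsheim's theorem and the implicit function theorem force $D(t_*)=0$. Up to the first zero of $D$ we have $b>0$, since $b^2=D+4P$. By (A.1), $\theta U_i$ diverges at that zero, which is therefore $t_*$. Finally $\gamma\ge2s_2\ge2e_2t^2$, so that $e_1t_*\le\rho$ for some $\rho<1$.

### 2.3. The characteristic equation

By (2.5), $Q$ decreases from $\infty$ to $0$ on $(0,t_*]$, with negative derivative. For $x\ge0$ we may thus define
$$\boxed{\;Q(t(x))=x^2,\qquad \lambda(x)=-\log t(x),\qquad S(x)=\int_0^x\lambda(y)\,dy\;}\tag{2.6}$$
The function $\lambda$ is strictly increasing. It is smooth in $(x,p)$ for $x>0$, and jointly continuous down to $x=0$ by Dini's theorem. Inverting $1/x=t/\sqrt D$ near $t=0$ shows that $x\,t(x)$ is analytic in $1/x$ at infinity, with value $1$. Consequently $\lambda$ is uniformly continuous, $t(x)$ is comparable to $(1+x)^{-1}$, and for every $\varepsilon>0$
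$$\inf\{\lambda(y+y')-\lambda(y):\ 0\le y\le y',\ y'\ge\varepsilon,\ p\in K\}>0.\tag{2.7}$$

Set $E_n=e^{NS(n/N)}$. The convexity of $S$ gives
$$t\Big(\frac nN\Big)^d\le\frac{E_{n-d}}{E_n}\le t\Big(\frac{n-d}N\Big)^d\le t_*^d,\qquad E_jE_l\le E_{j+l}.\tag{2.8}$$

For $d\le n/2$, take the terms of length $d$ in (2.2), and in each quadratic one replace the factor of smaller index by its planar part. The result is $(1+\frac1n)k(n,d)v_{n-d}$, where $k(n,1)=\frac n{n+1}e_1$ and, for $d\ge2$,
$$k(n,d)=\frac n{n+1}\bigg[e_1^{d-2}\Big(\frac{(n-d+1)^2}{N^2}+4e_2\Big)+\sum_{j=1}^{d-2}e_1^{d-2-j}\Big(12+\frac4j+\frac4{n-d}\Big)v_j^0\bigg].$$
Expanding at fixed $x$, we have
$$k(n,d)=k_0(x,d)+\frac{k_1(x,d)}n+O\Big(\frac{d^2}{n^2}k_0(x,d)\Big),\qquad |k_1|\le Cd\,k_0,\tag{2.9}$$
with generating functions
$$F=\sum_dk_0t^d=1+\frac{t^2}\gamma\big(x^2-Q(t)\big),\qquad F_1=\sum_dk_1t^d=-F-\frac{2x^2t^2}{\gamma^2}+\frac{4P}\gamma.\tag{2.10}$$
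The definition of $t(x)$ therefore says that
$$\sum_{d\ge1}k_0(x,d)\,t(x)^d=1.\tag{2.11}$$
The terms extend continuously to the compact set $[0,\infty]\times K$, where they still sum to $1$. By Dini's theorem the convergence is uniform.

## 3. Large $N$ Solution

### 3.1. An upper bound

We first show that for every $\eta>0$ there are $C$ and $N_0$ such that
$$v_n\le Ce^{\eta n}E_n\qquad(n\ge1,\ N\ge N_0).\tag{3.1}$$

Put $z_n=e^{-\eta n}v_n/E_n$. Choose $C_1\ge1$ and $J$ so that $n^2e^{-\eta n}v_n^0t_*^n$ is at most $C_1/2$ for all $n$, and at most $1/2$ for $n>J$. We prove by induction that $z_n\le C_1n^{-2}$ for all $n$, and that $z_n\le n^{-2}$ for $n>J$. In any fixed range $n\le n_1$ this holds for large $N$, since $v_n\to v_n^0$ and $E_n\ge t_*^{-n}$.

For $n>n_1$, divide (2.2) by $e^{\eta(n-1)}E_n$, and let $\delta=(e^\eta-1)/2$. By (2.8), the term $2e_1^{n-1}v_1$ becomes $O(\rho^n)$. The terms of the two sums become at most $C\rho^mz_l$ and $C\rho^mz_jz_l$. When $l$ is the largest index we have $n/l\le m+4$, and the series $\sum_{m,j}\rho^m(m+4)^2j^{-2}$ converges. Hence we can choose $d_0$ so that the terms of length greater than $d_0$ contribute at most $\delta n^{-2}$.

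In the terms of length $d\le d_0$, we use $z_{n-d}\le(n-d)^{-2}$, valid if $n_1\ge J+2d_0$. As $N\to\infty$ we also have $v_j/v_j^0\to1$ for $j\le d_0$, and $E_{n-d}/E_n\sim t(x)^d$ uniformly in $n$. By (2.9) and (2.11), these terms contribute at most $(1+\delta)n^{-2}$ once $n_1$ and $N$ are large.

Altogether $e^\eta z_n\le(1+2\delta)n^{-2}=e^\eta n^{-2}$, which closes the induction.

### 3.2. A bound on ratios

Next we show that for every $\eta>0$
$$\frac{v_l}{v_n}\le C(1+x)\,e^{\eta(n-l)}\frac{E_l}{E_n}\qquad(1\le l\le n).\tag{3.2}$$

Put $y_n=e^{\eta n}v_n/E_n$. By positivity and (2.8), for $n\ge 2d_0$,
$$y_n\ge e^\eta\sum_{d\le d_0}k(n,d)\,t(x)^d\,y_{n-d}.$$
By (2.9) and (2.11), we can choose $d_0$ and $n_1$ so that the coefficients on the right sum to at least $1$ for $n\ge n_1$. For such $n$ we get $y_n\ge\min(y_{n-1},\dots,y_{n-d_0})$.

Keeping a single term of (2.2) also gives $y_{l+1}\ge c\,y_l/(1+l/N)$ and $y_{l+2}\ge c\,y_l$ for all $l\ge1$. Using the first inequality at most once, we find $y_{l+i}\ge c\,y_l/(1+l/N)$ for $0\le i\le n_1+d_0$. The minimum principle extends this to all $i$, which is (3.2).

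### 3.3. Reduction to a linear recursion

Fix $\varepsilon>0$, and assume $n\ge\varepsilon N$ with $N$ large. Consider a term of one of the sums in (2.2), with $j\le l$ and with the convention $j=0$ in the linear sum. Its length is $d=m+j+2$. We claim that
$$e_1^m\frac{E_jE_l}{E_n}\le Ce^{-\kappa d},\tag{3.3}$$
with an extra factor $(1+x)^{-3}$ on the right if $j\ge1$ and $l\ge n/2$.

By (2.8), the left side is at most $\rho^m\,t(l/N)^2\,E_jE_l/E_{j+l}$, and
$$\log\frac{E_{j+l}}{E_jE_l}=\int_0^j\Big[\lambda\Big(\frac{l+s}N\Big)-\lambda\Big(\frac sN\Big)\Big]ds.$$
If $l\ge n/4$, this integral is at least $\kappa j$ by (2.7). If $l<n/4$, then $m\ge n/4$ and the factor $\rho^m$ suffices. When $l\ge n/2$ and $j\ge1$, we have $t(l/N)^2\le C(1+x)^{-2}$, and the range $0\le s\le1$ contributes at least $\log(1+x)-C$ to the integral. This proves the claim.

The rate $\kappa$ in (3.3) does not involve $\eta$, so we may take $\eta<\kappa/8$ in (3.1) and (3.2). There are $O(d)$ terms of length $d$, and $2e_1^{n-1}v_1$ is controlled directly by (3.2) and (2.8). We obtain
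$$\text{sum of the terms of length }d\ \le\ C(1+x)^3e^{-\kappa d/2}\,v_n.\tag{3.4}$$

We also need to compare $v_j$ with its planar part. Choose $\delta\le1/N_0$ with $\lambda(\delta)\le\lambda(0)+\eta$. For $j\le\delta N$, put $N'=j/\delta\in[N_0,N]$. Positivity of the coefficients in $N^{-2}$ gives $v_j(N)-v_j^0\le(N'/N)^2v_j(N')$. Applying (3.1) at $N'$, we find
$$0\le v_j-v_j^0\le C(j/N)^2e^{2\eta j}E_j.\tag{3.5}$$
For $j>\delta N$, the same bound follows at once from (3.1).

By (3.4), the terms of length $d>n/2$ total $O(n^3e^{-\kappa n/4})\,v_n$. In the others we replace $v_j$ by $v_j^0$. By (3.2), (3.5) and the stronger form of (3.3), the relative error is at most
$$\frac C{N^2(1+x)^2}\sum_{m,j}j^2e^{(3\eta-\kappa)(m+j)}\le\frac C{n^2}.$$
We conclude that, for all $n\ge\varepsilon N$,
$$\boxed{\;v_n=\big(1+O(n^{-2})\big)\sum_{d\le n/2}k(n,d)\,v_{n-d}\;}\tag{3.6}$$

### 3.4. An approximate solution

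With all planar quantities evaluated at $t=t(x)$, define
$$w_n=A(x)E_n,\qquad A(x)=\frac1{t^2}\sqrt{\frac{P\,\Pi\,\lambda'(x)}x}.\tag{3.7}$$
We now check that $w_n$ satisfies (3.6) as well.

At infinity, $\sqrt x\,A(x)$ is analytic in $1/x$, with value $\sqrt{e_3}$. Thus $x\lambda'$, $x^2\lambda''$, $x(\log A)'$ and $x^2(\log A)''$ are bounded for $x\ge\varepsilon/2$. For $d\le n/2$ it follows that $w_{n-d}/w_n\le C\,t(x/2)^d$, and Taylor's formula gives
$$\frac{w_{n-d}}{w_n}=t^d\Big[1+\frac1n\Big(\frac{d^2}2x\lambda'-d\,\frac{xA'}A\Big)\Big]+O\Big(\frac{d^4}{n^2}\,t(x/2)^d\Big).$$
Since $k_0(x,d)\le C(1+x^2)t_*^{-d}$ and $t(\varepsilon/2)<t_*$, we have
$$k_0(x,d)\,t(x/2)^d\le Ce^{-\kappa d}.\tag{3.8}$$
We may therefore sum the expansions, with the result
$$\sum_{d\le n/2}k(n,d)\frac{w_{n-d}}{w_n}=1+\frac1n\Big[F_1+\frac{x\lambda'}2\theta^2F-\frac{xA'}A\theta F\Big]+O(n^{-2}),\tag{3.9}$$
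where $\theta$ acts on $F$ at fixed $x$.

From (2.6) we have $x\lambda'=-2Q/\theta Q$. Viewing $A$ as a function of $t$, we also have $xA'/A=-x\lambda'\,\theta\log A$. At $t=t(x)$, (2.10) gives
$$F_1=-1-\frac{2D}{\gamma^2}+\frac{4P}\gamma,\qquad \theta F=-\frac{t^2}\gamma\theta Q,\qquad \theta^2F=-\frac{t^2}\gamma\Big(\theta^2Q+2\big(1+\gamma^{-1}\big)\theta Q\Big).$$
The bracket in (3.9) thus equals
$$\frac D\gamma\Big[\theta\log\big(A^2t^2|\theta Q|\big)-\frac{\gamma-4P}D\Big].$$
By (3.7), $A^2t^2|\theta Q|=2P\Pi/t^2$. The bracket therefore vanishes, by the identity (A.3).

### 3.5. Comparison of the two solutions

Let $u_n=v_n/w_n$ and $n_0=\lceil\varepsilon N\rceil$. For $n\ge n_0$, let $\mu(n,d)$ be the probability distribution on $1\le d\le n/2$ proportional to $k(n,d)w_{n-d}$. By (3.6) and (3.9),
$$u_n=\big(1+O(n^{-2})\big)\sum_d\mu(n,d)\,u_{n-d}.$$
By (3.8) we have $\mu(n,d)\le Ce^{-\kappa d}$, and $\mu(n,1)\ge c$ for $n\le2n_0$. These constants do not involve $\eta$.

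Consider the walk that jumps from $n$ to $n-d$ with probability $\mu(n,d)$, continued by unit steps below $n_0$. Let $X\in[n_0/2,n_0)$ be its first position below $n_0$. Each site is visited at most once, and $\sum_{n\ge n_0}n^{-2}=O(1/N)$. Hence
$$u_n=\big(1+O(1/N)\big)\,\mathbb E_n[u_X].\tag{3.10}$$

To compare starting points, run two independent walks from $2n_0$ and from $n\ge2n_0$, in rounds. If $y$ is the lower of the two positions, a round consists in running each walk until it is at or below $y-B$. Here $B$ is a constant, so large that a walk first enters $(-\infty,y]$ within $[y-B,y]$ with probability at least $1/2$. From there it reaches $y-B$ by unit steps with probability at least $c^B$. Each round thus ends in a meeting at $y-B$ with probability at least $c^{2B}/4$. After a meeting, the walks move together.

The decrease of $y$ in one round has a uniform exponential tail. For a small constant $\alpha>0$, the quantity $e^{\alpha(2n_0-y)}$, set to zero upon meeting, is therefore a supermartingale. The probability that $y$ falls below $n_0+B$ without a meeting is then at most $e^{-\alpha(n_0-B)}$. Outside this event, the two walks have the same $X$.

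On $[n_0/2,n_0)$ we have $ce^{-\eta n_0}\le u\le Ce^{\eta n_0}$, by (3.1) and by (3.2) with $l=1$. Taking $\eta=\alpha/4$, the two expectations in (3.10) agree up to a relative error $O(e^{-\alpha n_0/2})$. Since $\varepsilon$ was arbitrary, we have proved that
$$\boxed{\;u_n/u_{n'}=1+O(1/N)\qquad\text{for all }n,n'\ge\varepsilon N\;}\tag{3.11}$$
There is no upper limit on $n'$, so we may send it to infinity at fixed $N$.

## 4. Normalization

### 4.1. Character expansion at fixed weights

Let $f^\nu$ be the dimension of the irreducible representation $\nu$ of the symmetric group, and $c(\square)$ the content of a box of $\nu$. The central element $\sum_\tau a_i^{\#\mathrm{cycles}(\tau)}\tau$ acts on $\nu$ as $\prod_\square(a_i+c(\square))$. Frobenius' formula then gives the classical expansion (see e.g. [7], and compare Sect. 4 of [1])
$$\exp\sum_{n\ge1}H_n(a)\frac{t^n}n=\sum_\nu t^{|\nu|}\Big(\frac{f^\nu}{|\nu|!}\Big)^2\prod_{i=1}^3\prod_{\square\in\nu}\big(a_i+c(\square)\big).\tag{4.1}$$

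We use the following case of Bender's theorem [16]. If $c_n\sim C\,n!\,n^\alpha$ with $C>0$, and $G$ is analytic at $0$, then
$$[t^n]\,G\Big(\sum_{m\ge1}c_mt^m\Big)=G'(0)\,c_n+O(c_{n-1}).$$

Fix $a_i>0$ and write $|a|=\sum a_i$. The one-row diagram of size $m$ has weight asymptotic to $m!\,m^{|a|-3}/\prod\Gamma(a_i)$ in (4.1). A hook with arm $j$, leg $l$ and size $m=j+l+1$ has absolute weight at most
$$C\,m^{-2}\,j!\,l!\,\Big(\frac{j+1}{l+1}\Big)^{|a|}.$$
Relative to the row, this is $O\big(1/\binom{m-1}l\big)$ for $1\le l\le m-2$, and $O(m^{-2|a|})$ for the column. So the sum $\mathcal B_m$ of the absolute weights of the hooks of size $m$ is asymptotic to the weight of the row.

Now cut an arbitrary diagram into its diagonal hooks, which are distinct. The content product factorizes. Moreover $f^\nu/|\nu|!$ is at most the product of the same quantities for the hooks, because a standard tableau restricts to an increasing filling of each. With $\mathcal B=\sum\mathcal B_mt^m$, the diagrams of size $n$ other than hooks thus contribute at most $[t^n](e^{\mathcal B}-1-\mathcal B)=O(\mathcal B_{n-1})$.

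The row therefore dominates the right side of (4.1). A second application of Bender's theorem, to the logarithm, yields
$$H_n(a)\sim\frac{n!\;n^{|a|-2}}{\Gamma(a_1)\Gamma(a_2)\Gamma(a_3)}\qquad(n\to\infty,\ a\text{ fixed}).\tag{4.2}$$

### 4.2. Parametrization

To compute $S(x)$, put $\zeta_\pm=(b\pm\sqrt D)/2$, so that $\zeta_+\zeta_-=P$, and define
$$\ell_i=\log\frac{U_i+\zeta_+}{U_i+\zeta_-}.\tag{4.3}$$
From $\zeta_\pm^2=b\zeta_\pm-P$ we get $\prod_i(U_i+\zeta_\pm)=\zeta_\pm\Pi$, hence $e^L=\zeta_+/\zeta_-$. In terms of $\beta(y)=1/(e^y-1)$ and $q=-\beta'=\beta(1+\beta)$, we find
$$\beta(\ell_i)=\frac{U_i+\zeta_-}{\sqrt D},\qquad \beta(L)=\frac{\zeta_-}{\sqrt D},\qquad q(\ell_i)=\frac{p_it+P}D,\qquad q(L)=\frac PD.\tag{4.4}$$
It follows that $\sigma=1/\sqrt D$ and $-\partial_i\sigma=p_it/D$. As $\sqrt D=xt$, this means
$$\lambda=\log x+\Phi(\ell),\qquad p=-x\nabla\Phi(\ell).\tag{4.5}$$

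The expression $x(\log x+\Phi-1)+p\cdot\ell$ is stationary in $\ell$ by (4.5), so its $x$-derivative is $\lambda$. It tends to $0$ with $x$, because $\ell\to0$ while $\lambda$ stays bounded. Therefore
$$S=x(\lambda-1)+p\cdot\ell,\qquad \partial S/\partial p_i=\ell_i.\tag{4.6}$$

At $x=1$, the map $p\mapsto\ell$ is a diffeomorphism of $(0,\infty)^3$. Indeed, it has the smooth left inverse $-\nabla\Phi$, so its image is open and the Hessian $\Phi''$ is invertible there. The image is also closed, since $-\nabla\Phi$ is continuous with positive components on all of $(0,\infty)^3$.

### 4.3. The weighted sum

As $x\to\infty$ we have $1/t=x+e_1+O(1/x)$ and $\ell_i=\log(x/p_i)+O(1/x)$. Hence
$$S=x\log x-x+\sum_ip_i\Big(1+\log\frac x{p_i}\Big)+O(1/x),\qquad A\sim\sqrt{e_3/x}.$$
Comparing with (4.2) at $a=Np$, and using Stirling's formula, we get
$$\lim_{n\to\infty}u_n=\sqrt{\frac{2\pi}{e_3N^5}}\,\prod_i\frac{(a_i/e)^{a_i}}{\Gamma(a_i)}=\frac{1+O(1/N)}{2\pi N}.$$
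Together with (3.11), this determines the coefficients of the all-genus free energy. Uniformly for $p\in K$ and $x=n/N\ge\varepsilon$,
$$\boxed{\;H_n(Np)=\frac{A(x)}{2\pi x}\,N^ne^{NS(x)}\,\big(1+O(1/N)\big)\;}\tag{4.7}$$
Appendix B shows that $A(1)=1/(W\sqrt{\det\Phi''})$. Taking $N=n$, we obtain
$$H_n(np)=\Big(\frac ne\Big)^n\frac{\sigma^ne^{n\,p\cdot\ell}}{2\pi W\sqrt{\det\Phi''}}\,\big(1+O(1/n)\big),\qquad p=-\nabla\Phi(\ell).\tag{4.8}$$

## 5. Fixed Numbers of Vertices

### 5.1. Complex weights

For $\varphi\in\mathbb R^3$, let $\tilde p_k=p_ke^{i\varphi_k}$ and $\chi_n=v_n(\tilde p)/v_n(p)$, so that $|\chi_n|\le1$. Let $\|\varphi\|$ be the distance from $\varphi$ to the lattice $\Lambda$ generated by $2\pi\mathbb Z^3$ and $(\pi,\pi,\pi)$. We claim that for large integer $N$
$$|\chi_N|\le e^{-cN\|\varphi\|^2}.\tag{5.1}$$

For $N/2<n\le N$, let $\mu^*(n,d)$ be the fraction of the right side of the exact relation (2.2) carried by the terms of length $d$. These fractions decay exponentially in $d$ by (3.4). Those for $d=1,2$ are bounded below by (3.11). Since all coefficients in (2.2) are nonnegative,
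$$|\chi_n|\le\sum_d\mu^*(n,d)\,\omega_d\,|\chi_{n-d}|,$$
where $\omega_d=1$ for $d\ge3$ and
$$\omega_1=\frac{|e_1(\tilde p)|}{e_1(p)},\qquad \omega_2=\frac{|(n-1)^2N^{-2}+4e_2(\tilde p)|}{(n-1)^2N^{-2}+4e_2(p)}.$$
Expanding the squared moduli gives
$$2-\omega_1-\omega_2\ge c\sum_{j<k}\big[2-\cos(\varphi_j-\varphi_k)-\cos(\varphi_j+\varphi_k)\big]\ge c\|\varphi\|^2.$$
If $\alpha$ is a small enough multiple of $\|\varphi\|^2$, it follows that
$$\sum_d\mu^*(n,d)\,\omega_de^{\alpha d}\le1-c\|\varphi\|^2+C\alpha\le1.$$
The bound $|\chi_n|\le e^{-\alpha(n-N/2)}$, trivial for $n\le N/2$, thus propagates up to $n=N$. This proves (5.1).

### 5.2. The local limit

Take $N=n$, and let $\mathbf V$ be the random vector with law
$$\mathbb P(\mathbf V=V)=T_n(V)\prod_i(np_i)^{V_i}\big/H_n(np).\tag{5.2}$$
Its characteristic function is $\chi_n$. Write $p_i=e^{r_i}$, and let $\Psi(r)$ be the value of $S(1)$. By (4.5) and (4.6), its gradient and Hessian are
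$$\partial_i\Psi=p_i\ell_i=-\ell_i\partial_i\Phi,\qquad \Sigma=\operatorname{diag}(p_i\ell_i)-\operatorname{diag}(p)\,(\Phi'')^{-1}\operatorname{diag}(p).\tag{5.3}$$
Since $M=\operatorname{diag}(\ell)\,\Phi''\operatorname{diag}(\ell)-\operatorname{diag}(p_i\ell_i)$, we have
$$\det\Sigma\,\det\Phi''=\det M\,\prod_i(p_i/\ell_i).\tag{5.4}$$

To obtain uniform statements, it is enough to consider sequences along which $p$ converges. Applying (4.8) at $r$ and at $r+y/\sqrt n$ gives, for every real vector $y$,
$$\mathbb E\exp\big(y\cdot(\mathbf V-n\nabla\Psi)/\sqrt n\big)\longrightarrow\exp\big(y\cdot\Sigma y/2\big).$$
Thus $(\mathbf V-n\nabla\Psi)/\sqrt n$ converges in law to a Gaussian vector of covariance $\Sigma$, and the characteristic functions converge too. Passing to the limit in (5.1) shows that $\Sigma$ is positive definite. Hence $\Psi$ is strictly convex, and $\det M>0$ by (5.4).

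From $t(x)\le1/x$ and $t(x)<1/e_1$ we get $\Psi(r)\ge\max(-1,r_1,r_2,r_3)$. For $\xi\in\Delta$, the function $\Psi(r)-\xi\cdot r$ therefore tends to infinity with $|r|$. It has a unique critical point, which depends continuously on $\xi$. By (5.3) and Sect. 4.2, this proves that (1.3) has a unique solution.

Given $V$, choose $p$ so that $\nabla\Psi=V/n$. As $|V|\equiv|\mathbf V|\pmod2$, the function $\chi_ne^{-i\varphi\cdot V}$ is $\Lambda$-periodic. We apply Fourier inversion on a fundamental domain, of volume $(2\pi)^3/2$, and rescale $\varphi$ by $\sqrt n$. The bound (5.1) justifies dominated convergence, and we find
$$\mathbb P(\mathbf V=V)\sim\frac2{(2\pi n)^{3/2}\sqrt{\det\Sigma}}.\tag{5.5}$$
Finally $V_i=np_i\ell_i$, so that
$$(np_i)^{-V_i}e^{np_i\ell_i}\sim\sqrt{2\pi np_i\ell_i}\;\ell_i^{V_i}/V_i!\,.$$
Inserting this with (4.8), (5.4) and (5.5) into (5.2) gives (1.4), and completes the proof of the main result.

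### 5.3. Particular cases

Let $H_{n,g}(p)$ be the genus $g$ part of $H_n(p)$, and let $g/n$ stay in a compact subset of $(0,1/2)$. This polynomial is homogeneous of degree $|V|=n+2-2g$, so we are free to rescale $p$. By the convexity and growth of $\Psi$, exactly one rescaling achieves $p\cdot\ell=|V|/n$, where $p=-\nabla\Phi(\ell)$.

The Fourier argument along $\varphi_1=\varphi_2=\varphi_3$, where the period is $\pi$, gives $\mathbb P(|\mathbf V|=|V|)\sim2/\sqrt{2\pi n\Sigma_0}$, with $\Sigma_0=\sum_{i,j}\Sigma_{ij}$. With this normalization of $p$,
$$\boxed{\;H_{n,g}(p)\sim\Big(\frac ne\Big)^{2g-2}\frac{\sigma^n}{\pi W\sqrt{2\pi n\,\Sigma_0\det\Phi''}}\;}\tag{5.6}$$
This is the high genus counterpart of the planar law $n^{-5/2}t_*^{-n}$ of [1]. The critical coupling $t_*$ is replaced by the subcritical value $t(1)=1/\sigma$.

For equal weights, all $\ell_i$ are equal to one number $\ell$, determined by
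$$\xi(\ell):=\frac{3\ell\cosh\ell}{\sinh\ell+\sinh2\ell}=\frac{n+2-2g}n,\qquad\text{and}\qquad\sigma=\frac{4\cosh^3(\ell/2)}{\sinh(3\ell/2)}.$$
Here $p_i=\xi/(3\ell)$. The matrix $\Phi''$ has the double eigenvalue $(2\cosh\ell+1)/(4\sinh^2\ell)$, and by (5.3) the product of its third eigenvalue with $\Sigma_0$ is $p_i|\xi'(\ell)|$. The number of rooted tri-colored triangulations of genus $g$ with $2n$ triangles, which is also that of rooted bipartite maps of genus $g$ with $n$ edges, is therefore
$$\boxed{\;H_{n,g}(1,1,1)\sim\frac{\sqrt3}{2\pi}\,\frac{\sqrt{\ell/|\xi'(\ell)|}}{\sinh\ell+\sinh2\ell}\;\Big(\frac{n\sigma}e\Big)^n\frac{(3\ell)^{n+2-2g}}{(n+2-2g)!}\;}\tag{5.7}$$

## 6. Conclusion

We have extended the tri-coloring entropy of [1] to surfaces whose genus is proportional to their area, and have found the power of $n$ and the multiplicative constant as well. The planar solution enters through the single equation $D(t)=x^2t^2$, which at $x=0$ is the equation for the critical point.

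Formula (1.4) is not proved on the boundary of $\Delta$, where the genus or one of the $V_i$ is $o(n)$. In particular, the passage to the double scaling window $n\sim N^{4/5}$ would need new estimates, because the gap (2.7) closes as $\varepsilon\to0$. The recursion of [7] for uncolored triangulations has a shape similar to (2.2). We expect the method to apply to it, but have not carried this out.

## Appendix A. Planar identities

Equation (2.3) reads $p_it=U_i(b+U_i)$. Taking symmetric functions gives
$$e_1t=1-b-2s_2,\qquad e_2t^2=bs_2+s_2^2-bP-2P,\qquad e_3t^3=P(b^2+bs_2+P).$$
We also have $\Pi=b+s_2-P$. With $\Xi=\prod(b+2U_i)$, direct expansion gives
$$\Xi=b(4\Pi-D)-2D,\qquad \sum_i\frac{U_i}{b+2U_i}=1-\frac D\Xi.$$
The Jacobian matrix of (2.3) has entries $(b+2U_i)\delta_{ij}-U_i$, so its determinant is $D$. Applying $\theta$ to (2.3) and solving the linear system, we obtain
$$\theta\log U_i=\frac12+\frac{(b+2U_j)(b+2U_k)}{2D},\tag{A.1}$$
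and then
$$\theta\log P=1+\frac{2\Pi}D,\qquad \theta b=1+b-\frac{2b\Pi}D.\tag{A.2}$$
These imply $\theta(Pb/t^2)=P/t^2$.

At $N=\infty$, the recursion is equivalent to
$$\gamma(\gamma\,\theta h+h)=2e_3t+t^2\big(4e_2\,\theta h+6(\theta h)^2+4h\,\theta h\big).$$
For $h=Pb/t^2$, both sides equal $2P(b+s_2)(b+2s_2)/t^2$. This proves (2.4), and (2.5) follows by substitution.

Finally, put $Y_i=p_it+P=U_i\Pi/(1-U_i)$, so that $Y_1Y_2Y_3=P\Pi^2$. By (A.2), $\theta(Y_i/t)=\theta(P/t)=2P\Pi/(tD)$. Since $(P\Pi/t^2)^2=(P/t)\prod(Y_i/t)$, we get
$$\theta\log\frac{P\Pi}{t^2}=\frac{P\Pi}D\Big(\frac1P+\sum_i\frac1{Y_i}\Big)=\frac{\Pi+s_2-3P}D=\frac{\gamma-4P}D.\tag{A.3}$$

## Appendix B. The amplitude at $x=1$

Differentiating (4.5) in $x$ at fixed $p$ gives
$$\lambda'(1)=1-\nabla\Phi^{T}(\Phi'')^{-1}\nabla\Phi=\frac{\det(\Phi''-\nabla\Phi\nabla\Phi^{T})}{\det\Phi''}.$$
The matrix in the numerator is $-\sigma$ times the Hessian of $1/\sigma$. By (4.4), $\partial_i(1/\sigma)=p_it$, so this Hessian has determinant $D\det(\partial U/\partial\ell)$.

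Again by (4.4), $U_i=(\beta(\ell_i)-\beta(L))/\sigma$, whence
$$\frac{\partial U_i}{\partial\ell_j}=-\frac1{\sqrt D}\big[Y_i\delta_{ij}-P(1-U_i)-U_iY_j\big].$$
The bracket is a rank two perturbation of a diagonal matrix. Its determinant is
$$P\Pi^2\,\det\begin{pmatrix}1-\big(s_2-5P-bP\big)/\Pi&-(2+b)/\Pi\\-P(2+b)&b\end{pmatrix}=P\Pi D.$$
Using $\sigma=D^{-1/2}$, we deduce that $\lambda'(1)=P\Pi/(D\det\Phi'')$. In particular $\det\Phi''>0$.

The addition formula for $\coth$ turns (1.2) into the product $\sigma^2=W^2q(L)\prod q(\ell_i)$. By (4.4), this says that $(P\Pi)^2=D^3/W^2$. Since $t^2=D$ at $x=1$, we conclude that
$$A(1)^2=\frac{(P\Pi)^2}{D^3\det\Phi''}=\frac1{W^2\det\Phi''}.$$

## References

[1] P. Di Francesco, B. Eynard and E. Guitter, *Coloring random triangulations*, Nucl. Phys. **B516** (1998) 543, cond-mat/9711050.

[2] D. Arquès, *Relations fonctionnelles et dénombrement des hypercartes planaires pointées*, Lecture Notes in Math. **1234** (1986) 5.

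[3] J. Bouttier, P. Di Francesco and E. Guitter, *Counting colored random triangulations*, Nucl. Phys. **B641** (2002) 519.

[4] G. Chapuy, *Asymptotic enumeration of constellations and related families of maps on orientable surfaces*, arXiv:0805.0352.

[5] A. Giorgetti and T. R. S. Walsh, *Enumeration of hypermaps of a given genus*, arXiv:1510.09019.

[6] M. Kazarian and P. Zograf, *Virasoro constraints and topological recursion for Grothendieck's dessin counting*, Lett. Math. Phys. **105** (2015) 1057, arXiv:1406.5976.

[7] I. P. Goulden and D. M. Jackson, *The KP hierarchy, branched covers, and triangulations*, Adv. Math. **219** (2008) 932, arXiv:0803.3980.

[8] T. Budzinski and B. Louf, *Local limits of uniform triangulations in high genus*, Invent. Math. **223** (2021) 1, arXiv:1902.00492.

[9] T. Budzinski and B. Louf, *Local limits of bipartite maps with prescribed face degrees in high genus*, arXiv:2012.05813.

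[10] O. Angel, G. Chapuy, N. Curien and G. Ray, *The local limit of unicellular maps in high genus*, Electron. Commun. Probab. **18** (2013).

[11] A. Elvey Price, W. Fang, B. Louf and M. Wallner, *Bivariate asymptotics via random walks: application to large genus maps*, arXiv:2506.06924.

[12] S. Barazer and B. Louf, *High genus one part monotone Hurwitz numbers*, arXiv:2604.01190.

[13] Z. Gao and M. Kang, *Counting cubic maps with large genus*, AofA 2020, LIPIcs **159**, 13:1.

[14] Z. Gao, *The genus distribution of cubic graphs and asymptotic number of rooted cubic maps with high genus*, Electron. J. Combin. **31** (2024) P2.49.

[15] B. Louf and L. Teyssier, *Very high genus double Hurwitz numbers via mixing times*, arXiv:2610.16818.

[16] E. A. Bender, *An asymptotic expansion for the coefficients of some formal power series*, J. London Math. Soc. (2) **9** (1975) 451.
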